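\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{T}{Theorem}
\newtheorem{Proposition}[T]{Proposition}
\newtheorem{Lemma}[T]{Lemma}
\newtheorem*{claim}{Claim}

\def\cc{\mathcal{C}}
\def\co{\mathcal{O}}
\def\cu{\mathcal{U}}
\def\cn{\mathcal{N}}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\per}{\operatorname{Per}}

\begin{document}

\title{On the Number of Attractors for piecewise $C^2$ Maps of the Interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-flat piecewise $C^2$ map of the interval with $d$ exceptional points has at most $2^d-1$ non-periodic attractors, and that this bound is attained for every $d$. The omega-limit set of almost every point, when infinite, is determined by the exceptional points that its orbit approaches from both sides. We also find a quadratic Lorenz map with a wandering interval and no Cherry attractor, which disproves a conjecture of Martens and de Melo.
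\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Attractors describe the future of the orbits that one can observe, and their finiteness is at the centre of Palis' global conjecture \cite{Pa}. Once finiteness is known for a class of systems, one may ask how many attractors there can be.

For smooth non-flat maps of the interval, the work of Blokh and Lyubich \cite{BL}, Lyubich \cite{Ly} and van Strien and Vargas \cite{vSV} bounds the number of non-periodic attractors by the number of critical points.

For maps with discontinuities, Keller and St.~Pierre \cite{KSP} treated Lorenz maps with negative Schwarzian derivative. Brand\~ao, Palis and Pinheiro then proved finiteness for any number $d$ of exceptional points, first with negative Schwarzian derivative \cite{BPP14} and then for all non-flat piecewise $C^2$ maps \cite{BPP}. Their proof gives the bound $4^d+d-1$. Later, Pinheiro \cite{Pi} obtained the bound $4^d+d$ for topological attractors, and the bound $d$ when there are no wandering intervals. We know of no better general bound.

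Here we find the exact maximum, which is $2^d-1$.

\subsection{Statement of the main results}

Let $\cc\subset(0,1)$ be a finite set, the \emph{exceptional set}, and let $f:[0,1]\setminus\cc\to[0,1]$ be a $C^2$ map with $Df\ne0$. We call $f$ a \emph{non-flat piecewise $C^2$ map} if, on each side of each $c\in\cc$, it has the form
$$f(x)=v\pm|\phi(x)|^{\ell}.$$
Here $\ell\ge1$, and $\phi$ is a $C^2$ diffeomorphism of a closed one-sided neighbourhood of $c$ with $\phi(c)=0$. The data $v,\ell,\phi$ and the sign may depend on the side.

A \emph{non-periodic attractor} is an infinite compact set $A$ such that $\{x\,;\,\omega(x)=A\}$ has positive Lebesgue measure. These are the Milnor attractors counted in \cite{BPP}. We write $\beta_f(A)=\{x\,;\,\omega(x)\subset A\}$, and $\mathbb B_0(f)$ for the union of the basins of the attracting periodic-like (that is, one-sided periodic) orbits. A \emph{cycle of intervals} is a transitive finite union of non-trivial closed intervals. We call a cycle $A$ \emph{full} if $\omega(y)=A$ for almost every $y\in A$.

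For $c\in\cc$, let $V(c_-)$ and $V(c_+)$ be the closures of the lateral orbits $\{f^k(c_\pm)\,;\,k\ge1\}$. Finally, let
$$B(x)=\{c\in\cc\,;\,\text{the orbit of $x$ accumulates on $c$ from both sides}\}.$$

\begin{maintheorem}[The upper bound]\label{ThA}
Let $f$ be a non-flat piecewise $C^2$ map with $\#\cc=d$. Outside a set of measure zero, the points $x$ with infinite $\omega(x)$ have the following properties.
\begin{enumerate}
\item $B(x)\neq\emptyset$.
\item Either $\omega(x)$ is a full cycle of intervals, or $\omega(x)=\bigcup_{c\in B(x)}V(c_-)\cup V(c_+)$.
\item $\omega(x)$ depends only on $B(x)$.
\end{enumerate}
Consequently, the non-periodic attractors $A_1,\dots,A_n$ of $f$ number $n\le 2^d-1$, and
$$\leb\big(\beta_f(A_1)\cup\dots\cup\beta_f(A_n)\cup\mathbb B_0(f)\cup\co_f^-(\per(f))\big)=1.$$
\end{maintheorem}

For $d=1$ the bound is attained by $4x(1-x)$. It is attained for all larger $d$ as well.

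\begin{maintheorem}[Sharpness]\label{ThB}
For every $d\ge2$ there is a non-flat piecewise $C^\infty$ map with $d$ exceptional points and exactly $2^d-1$ non-periodic attractors. Each of them is the omega-limit set of a wandering interval, and each has an isolated point.
\end{maintheorem}

The isolated points show that the classification of non-periodic attractors as cycles of intervals or Cantor sets, stated in \cite[Theorem C]{BPP} and \cite[Theorem A]{Pi}, does not hold in general. (We use the numbering of the arXiv versions.) Claim~2 in the proof in \cite{BPP} infers, from the non-recurrence of one side of $c$, that the critical orbits stay away from $c$. In our examples the orbit of $c_+$ accumulates on $c$, but only from the left. The finiteness proved in \cite{BPP} is not affected, and it follows again from Theorem~\ref{ThA}.

Martens and de Melo conjectured that a $C^2$ Lorenz map of exponent greater than one can have a wandering interval only if it has a Cherry attractor \cite[Conjecture 1.14]{MM}. A Cherry attractor arises when the map, or one of its renormalizations, is injective and has no periodic points on the interval between its two critical values. The mechanism behind Theorem~\ref{ThB} also gives a counterexample to this conjecture.

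\begin{maintheorem}\label{ThC}
There is $v\in(-1,0)$ such that the Lorenz map of $[-1,1]$
$$f_v(x)=\begin{cases}1-2x^2&\text{if }x<0,\\ v+(1-v)x^2&\text{if }x>0\end{cases}$$
has a wandering interval and no Cherry attractor.
\end{maintheorem}

Several ideas come from earlier work. Changing the map where an orbit does not go is the method of \cite{BPP14,BPP}, and Proposition~\ref{PropDich} is a slightly stronger form of \cite[Theorem 1]{BPP}. The passage to a continuous map in Proposition~\ref{PropB} is used for wandering intervals of Lorenz maps in \cite{MM,MW}. The successive perturbations in Section~\ref{SecC} are in the spirit of Colli and Vargas \cite{CV}.

\section{Setting and preliminary facts}

We extend $f$, without new exceptional points, to $M=[-1,2]$, so that $f(\partial M)\subset\partial M$ and $|Df|<1$ on $\partial M$. Fix an open neighbourhood $\Omega$ of $\partial M$ in $M$ with $f(\Omega)\subset\Omega$ and $\overline\Omega\cap[0,1]=\emptyset$. We write $x_i=f^i(x)$. Let $X$ be the set of $x\in[0,1]$ whose orbit avoids $\cc$ and whose omega-limit set is infinite.

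A point $p$ has two \emph{sides} $p_-$ and $p_+$, with \emph{base point} $p$ and neighbourhoods $N_\varepsilon(p_-)=(p-\varepsilon,p)$ and $N_\varepsilon(p_+)=(p,p+\varepsilon)$. The side opposite to $\alpha$ is $\bar\alpha$. A side \emph{lies in} a set if one of its neighbourhoods does. The map $f$ sends sides to sides. Let $\cc_\pm$ be the set of sides of points of $\cc$, and let
$$S(x)=\{\alpha\in\cc_\pm\,;\,\text{the orbit of $x$ meets $N_\varepsilon(\alpha)$ for all }\varepsilon>0\}.$$
If $\alpha\in S(x)$, then $V(\alpha)\subset\omega(x)$.

The \emph{laps} are the components of $M\setminus\cc$. The \emph{itinerary} of a point or side is the sequence of laps that it visits. The points whose itineraries begin with a given word of length $n$ form an interval, an \emph{$n$-cylinder}. We write $Z_n(\alpha)$ for the $n$-cylinder in which $\alpha$ lies. A \emph{homterval} is a non-trivial interval on which all iterates are defined.

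The points with a given periodic itinerary form an interval that some iterate maps monotonically into itself, so they have finite omega-limit sets. Therefore:
\begin{equation}\label{EqHom}
\begin{gathered}
\text{if $x\in X$, its itinerary is not eventually periodic,}\\
\text{and its orbit meets each homterval at most once.}
\end{gathered}
\end{equation}
In particular, a homterval that meets $X$ has pairwise disjoint images. It is thus a \emph{wandering interval}, and all its points have the same omega-limit set.

Conversely, an infinite orbit with finite omega-limit set approaches only finitely many sides, and it ends up following a cycle of sides that attracts it. So $[0,1]\setminus X=\mathbb B_0(f)\cup\co_f^-(\per(f))\cup\co_f^-(\cc)$, and the last set is countable.

\begin{Lemma}\label{LemCycle}
Suppose that $x\in X$ and that $A=\omega(x)$ contains an open interval $J$. Then $A$ is a cycle of intervals, it contains no homterval, and it has a point of $\cc$ in its interior. Moreover, $\bigcup_{k\ge0}f^k(J)$ is all of $A$ except for a finite set.
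\end{Lemma}
\begin{proof}
By \eqref{EqHom}, $A$ contains no homterval. The open set $G=\bigcup_k f^k(J)\subset A$ contains a tail of the orbit of $x$, so $\overline G=A$. A component of $G$ that misses $\cc$ is mapped into a single component. As it is not a homterval, it reaches after finitely many steps a component that meets $\cc$. There are finitely many of these, and each is mapped into finitely many components. So $G$ has finitely many components, and one of them meets $\cc$.
\end{proof}

Two such cycles with a common interior point coincide, so there are finitely many of them.

We say that an interval $W$ is \emph{$\kappa$-inside} $T$ if $T$ contains the open $\kappa|W|$-neighbourhood of $W$. The following form of the Koebe principle is \cite[Proposition 2]{vSV}, as stated for piecewise maps in \cite[Proposition 3]{BPP}.

\begin{Proposition}\label{PropKoebe}
Let $g$ be a non-flat piecewise $C^2$ map and let $\kappa,\Sigma>0$. There is $D$ with the following property. Suppose that $W\subset T$ are intervals, $g^n|_T$ is a diffeomorphism, $g^n(W)$ is $\kappa$-inside $g^n(T)$, and $\sum_{i<n}|g^i(W)|\le\Sigma$. Then $|Dg^n(y)|\le D|Dg^n(z)|$ for all $y,z\in W$.
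\end{Proposition}

\begin{Lemma}\label{LemMacro}
Under the same hypotheses, $W$ is $\kappa'$-inside $T$, where $\kappa'=\kappa'(g,\kappa,\Sigma)>0$.
\end{Lemma}
\begin{proof}
We may assume $\kappa\le1$. On either side of $W$, take the largest adjacent interval $R$ such that $r_i:=|g^i(R)|/|g^i(W)|\le1$ for all $i\le n$ and $r_n\le\kappa/2$. Proposition~\ref{PropKoebe} applies to $g^{n-i}$ on $g^i(W\cup R)$, with the constants $\kappa/3$ and $2\Sigma$. So every $r_i$ is within a factor $D$ of $r_n$. By maximality some $r_i$ is at least $\kappa/2$, and hence $r_0\ge\kappa/(2D^2)$.
\end{proof}

On a lap, $|Dg|$ is comparable to a product of non-negative powers of the distances to the two ends. So for every $\kappa>0$ there is $\kappa'>0$ such that, for adjacent intervals $W,R$ in a lap,
\begin{equation}\label{EqQS}
|g(R)|\ge\kappa|g(W)|\ \Longrightarrow\ |R|\ge\kappa'|W|.
\end{equation}

We also need some results on continuous maps $h$. An open interval $J$ is \emph{nice} if the orbit of $\partial J$ avoids $J$. Its \emph{return domains} are the components of the domain of its first return map. Three elementary facts will be used. Components of preimages of a nice interval are nice. If a component of $h^{-a}(J)$ meets a component of $h^{-b}(J)$ and $a>b$, it is contained in it. The components obtained by pulling $J$ back along an orbit, from its first visit to $J$, are pairwise disjoint.

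\begin{T}[van Strien--Vargas \cite{vSV}]\label{ThvSV}
Let $h:M\to M$ be continuous, with $h(\partial M)\subset\partial M$. Suppose that $h$ is a $C^2$ local diffeomorphism except at finitely many critical points $c$, near which $h=h(c)\pm|\phi|^\ell$ for some $\ell>1$ and some $C^2$ diffeomorphism $\phi$ with $\phi(c)=0$.
\begin{enumerate}
\item For almost every $x$, the set $\omega(x)$ is a periodic orbit, a cycle of intervals, or a minimal Cantor set containing a critical point.
\end{enumerate}
Let $c$ be a critical point in a minimal Cantor set.
\begin{enumerate}\setcounter{enumi}{1}
\item As an interval $J\ni c$ shrinks to $c$, the lengths of the components of $h^{-n}(J)$ tend to zero, uniformly in $n\ge0$.
\item Either there are arbitrarily short closed intervals $Y\ni c$ with $h^r(Y)\subset Y$ for some $r\ge1$, or there are $\xi>0$ and arbitrarily short nice intervals $J\ni c$ all of whose return domains are $\xi$-inside $J$.
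\end{enumerate}
\end{T}

Item (2) is the contraction principle together with the absence of wandering intervals; see also \cite[Chapter IV]{MvS}. For (3), take the principal nest $J^0\supset J^1\supset\cdots$ of a short nice interval around $c$. If all but finitely many returns are central, the first alternative occurs. Otherwise, by Theorem~A of \cite{vSV}, $J^{k+1}$ is uniformly inside $J^k$ for infinitely many $k$. By Theorem~C(1) of \cite{vSV} and its erratum, the return domains of such a $J^{k+1}$ are uniformly inside $J^{k+1}$.

\section{Holes and pull-backs}

Let $x\in X$ and $S=S(x)$. Choose a rational $\delta>0$ such that the intervals $N_{2\delta}(\alpha)$, $\alpha\in\cc_\pm$, are disjoint from each other and from $\overline\Omega$, and such that the orbit of $x$ avoids those with $\alpha\notin S$. The intervals $N_\delta(\alpha)$ with $\alpha\notin S$ are the \emph{holes}.

Change $f$ inside the holes to get a non-flat piecewise $C^2$ map $g$ such that $g(\alpha)$ has its base point in $\partial M$ for every $\alpha\notin S$. We call $g$ a \emph{reduction} for $x$. We allow two rational points outside $\overline\Omega$ and outside the closure of the orbit of $x$ to be added to $\cc$ beforehand. The orbit of $x$, the set $S$ and the orbits of the sides in $S$ are the same for $f$ and $g$. When we work with $g$, laps and cylinders are those of $g$.

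The compact set
$$K=M\setminus\bigcup_{k\ge0}g^{-k}(\Omega)$$
satisfies $g(K\setminus\cc)\subset K$. It contains $x$, $\omega(x)$ and $\co_g^-(\cc)$. There is $\delta'>0$ such that $K\cap N_{\delta'}(\alpha)=\emptyset$ for all $\alpha\notin S$.

We fix one $g$ for each choice of $S$, $\delta$ and the added points, so there are only countably many reductions. Hence \emph{almost every $x\in X$ is a density point of $K$ for each of its reductions}. We call such points \emph{typical}.

Let $T\ni x_t$ be an open interval disjoint from $\Omega$. Its \emph{pull-backs} are $T_t=T$ and $T_i=L_i\cap g^{-1}(T_{i+1})$, where $L_i$ is the lap of $x_i$. An index $i<t$ is a \emph{cut} of $T$, \emph{caused by} $\beta\in\cc_\pm$, if $\beta$ lies in $T_i$. In that case $g^{t-i}(\beta)$ lies in $T$, and so $\beta\in S$. If $i$ is not a cut, $g$ maps $T_i$ onto $T_{i+1}$.

We say that $W\subset T$ is \emph{$\kappa$-inside $T$ modulo $K$} if the open $\kappa|W|$-neighbourhood of $W$ is contained in $M$ and meets $K$ only in $\overline T$.

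\begin{Proposition}\label{PropPor}
Let $g$ be a reduction for $x\in X$. Suppose that there are constants $\kappa,\Sigma,N>0$ and, for infinitely many $t$, open intervals $x_t\in W\subset T\subset M\setminus\Omega$ such that
\begin{enumerate}
\item[(a)] $W$ is $\kappa$-inside $T$ modulo $K$;
\item[(b)] $\sum_{i\le t}|W_i|\le\Sigma$;
\item[(c)] $T$ has at most $N$ cuts, and $\bar\beta\notin S$ for every $\beta$ that causes a cut;
\item[(d)] for some $i\le t$, the intervals $W_i$ and $T_i$ have a common endpoint in $\cc$.
\end{enumerate}
Then $x$ is not a density point of $K$.
\end{Proposition}
\begin{proof}
The point is that the space lost at a cut is replaced by the hole on the other side.

\begin{claim}
$W_0$ is $\kappa_0$-inside $T_0$ modulo $K$, with $\kappa_0>0$ independent of $t$.
\end{claim}
\begin{proof}[Proof of the Claim]
Suppose that $W_i$ is $\kappa_i$-inside $T_i$ modulo $K$ for some $i>0$. We prove the same at a smaller index which is $0$ or a cut, with a constant depending only on $\kappa_i$, $\Sigma$ and $g$. The Claim then follows in at most $N+1$ steps.

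Let $\widehat T_i$ be the $\kappa_i|W_i|$-neighbourhood of $W_i$. Pull it back along the orbit for as long as the inverse branch is defined on the whole interval. We arrive at an open interval $\widehat T_l$, where $l=0$ or $\widehat T_l\not\subset g(L_{l-1})$. As $K$ is forward invariant, $\widehat T_l\cap K\subset\overline{T_l}$. By Lemma~\ref{LemMacro}, $W_l$ is $\kappa'$-inside $\widehat T_l$. If $l=0$ we are done. Otherwise put $j=l-1$.

Let $u$ be an endpoint of $g(L_j)$ that belongs to $\widehat T_l$; there is at least one. As $u\notin\partial M$, the corresponding end of $L_j$ is a side $\beta\in S$. Then $u\in\omega(x)\subset K$, so $u\in\overline{T_l}$, and so $\beta$ lies in $T_j$. In particular, $j$ is a cut.

Now take either side of $W_j$, and let $R$ be the interval of length $\frac12\kappa'|g(W_j)|$ adjacent to $g(W_j)$ on the corresponding side. Then $\overline R\subset\widehat T_l$. If $R\subset g(L_j)$, its preimage in $L_j$ meets $K$ only in $\overline{T_j}$, and by \eqref{EqQS} its length is at least a definite multiple of $|W_j|$. If not, $\overline R$ contains an endpoint $u$ as above. Then $T_j$ reaches the base point of $\beta$, and beyond it lies $N_{\delta'}(\bar\beta)$, which misses $K$ by (c).
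\end{proof}

Pulling back the endpoint in (d), we find a common endpoint $z\in\co_g^-(\cc)\subset K$ of $W_0$ and $T_0$. By the Claim, the open interval of length $\kappa_0|W_0|$ adjacent to $W_0$ at $z$ misses $K$. Since $x\in W_0$, it is enough to show that $\liminf|W_0|=0$.

Suppose not. Then $z$ bounds a gap of $K$ whose length is bounded below, so $z$ takes the same value for infinitely many $t$. The interval between this $z$ and $x$ is then a homterval, and one of its images is of the form $N_\varepsilon(\beta)$ with $\beta\in\cc_\pm$. If $\beta\in S$, the orbit of $x$ meets this homterval infinitely often. If $\beta\notin S$, the itinerary of $x$ is eventually that of a point of $\partial M$. Both cases contradict \eqref{EqHom}.
\end{proof}

Conditions (b) and (c) will usually come from the next lemma, in which the orbit follows a critical orbit for a record time.

\begin{Lemma}\label{LemExc}
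Let $g$ be a reduction for $x\in X$. Let $\cu\subset M\setminus\Omega$ be a union of $n$-cylinders that the orbit of $x$ visits infinitely often. Let $\alpha\in S$ be such that no $g^k(\alpha)$ with $k\ge1$ lies in $\cu$. Given $m>n$, let $s$ be the first time with $x_s\in Z_m(\alpha)$, and let $t$ be the first time $t\ge s+m$ with $x_t\in\cu$. Let $W$ be the $n$-cylinder of $x_t$. Then:
\begin{enumerate}
\item for any $T\ni x_t$, the pull-backs $T_0,\dots,T_s$ are pairwise disjoint;
\item $x_j\in\cu$ for at most $n$ indices $j\in(s,t]$;
\item $\sum_{i\le t}|W_i|\le(n+1)|M|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $T_i$ meets $T_j$ with $i<j\le s$, the itineraries of $x_i$ and $x_j$ agree for $t-j\ge s-j+m$ steps. So $x_{s-(j-i)}\in Z_m(\alpha)$, contrary to the choice of $s$.

(2) For $1\le k\le m-n$, the point $x_{s+k}$ is in the same $n$-cylinder as $g^k(\alpha)$, hence not in $\cu$. This leaves the indices $s+m-n<j<s+m$ and $j=t$.

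(3) Each $W_i$ is a $(t-i+n)$-cylinder. So if $W_i$ meets $W_j$ with $s<i\le j$, then $x_{t-(j-i)}\in W$. By (2), no point belongs to more than $n$ of the intervals $W_{s+1},\dots,W_t$. Now add (1).
\end{proof}

\section{One-sided accumulation}

\begin{Proposition}\label{PropB}
For almost every $x\in X$, the set $B(x)$ is not empty.
\end{Proposition}
\begin{proof}
Let $x$ be typical with $B(x)=\emptyset$, let $g$ be a reduction, and put $A=\omega(x)$. By Lemma~\ref{LemCycle}, $A$ is nowhere dense.

Every point of $\cc$ has a hole on at least one side. So there is a continuous map $h$ as in Theorem~\ref{ThvSV} that equals $f$ outside $\cc$ and the holes. Indeed, at the base point of $\beta\in S$ we continue the formula $v\pm|\phi|^\ell$ to the other side if $\ell>1$, and we continue $f$ as a local diffeomorphism if $\ell=1$. In the rest of the holes we interpolate, with finitely many quadratic turning points. Only countably many maps $h$ are needed. After discarding a null set, $A$ is therefore a minimal Cantor set containing a critical point $c$ of $h$.

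The first alternative of Theorem~\ref{ThvSV}(3) cannot occur. An interval shorter than $\delta$ with both endpoints in $A$ misses the holes. It therefore has no point of $\cc$ in its interior, and $h$ is monotone on it. If $Y\ni c$ is short and $h^r(Y)\subset Y$, then all the $h^j(Y)$ are shorter than $\delta$, by Theorem~\ref{ThvSV}(2). So $h^r$ would map the convex hull of $A\cap Y$ monotonically into itself, and $\omega(c)$ would be finite.

Thus there are arbitrarily short nice intervals $J\ni c$ whose return domains are $\xi$-inside $J$. We take $J$ so short that all components of its preimages under $h$ are shorter than $\delta$. Let $Q=\cc\cap A$, the set of base points of $S$. By minimality, the orbit of each $e\in Q$ enters $J$ infinitely often. Define:
\begin{itemize}
\item $k(e)\ge1$, the first time it enters $J$;
\item $R(e)$, the return domain containing $h^{k(e)}(e)$;
\item $U(e)$, the component of $h^{-k(e)}(R(e))$ containing $e$.
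\end{itemize}
Let $s$ be the first time at which $x_s\in U(e)$ for some $e\in Q$. Put $t=s+k(e)$, $W=R(e)$ and $T=J$. As $J$ shrinks, $t\to\infty$. We check the hypotheses of Proposition~\ref{PropPor}; (a) is clear.

Let $\widetilde W_i$ and $\widetilde T_i$ be the components of $h^{-(t-i)}(W)$ and $h^{-(t-i)}(T)$ that contain $x_i$. They are shorter than $\delta$, and $g=h$ on the part of $L_i$ within distance $\delta$ of $x_i$. Hence $W_i\subset\widetilde W_i$ and $T_i\subset\widetilde T_i$. The intervals $\widetilde W_0,\dots,\widetilde W_s=U(e)$ are pairwise disjoint, since $s$ is the first visit of $x$ to the nice interval $U(e)$. So are $\widetilde T_{s+1},\dots,\widetilde T_t$, by the definition of $k(e)$. This gives (b).

Suppose that $j$ is a cut caused by a side with base point $e'\in Q$. The orbit of $e'$ avoids $\partial J$, so $e'\in\widetilde T_j$ and $t-j\ge k(e')$. If $t-j>k(e')$, then $\widetilde T_{j+k(e')}\subset R(e')$. In that case $x_j\in U(e')$, and so $j\ge s$. Thus each $e'$ accounts for at most one cut $j<s$, and by disjointness for at most one cut $j>s$. This gives (c), with $N=2\#Q+1$.

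Finally, some $W_i$ with $s\le i<t$ has an endpoint in $\cc$. Otherwise $h^{t-s}$ would map $W_s$ diffeomorphically onto $W$, and $W_s$ would equal $U(e)$, which is not contained in a lap. This endpoint is also an endpoint of $T_i$, so (d) holds. Proposition~\ref{PropPor} now contradicts the fact that $x$ is typical.
\end{proof}

For $\alpha,\beta\in\cc_\pm$, write $\beta\preceq\alpha$ if for every $\varepsilon>0$ some $f^k(\alpha)$ with $k\ge0$ lies in $N_\varepsilon(\beta)$. This relation is reflexive and transitive, and $\beta\preceq\alpha$ implies $V(\beta)\subset V(\alpha)$.

\begin{Proposition}\label{PropDom}
Let $x$ be typical with $B(x)\ne\emptyset$. For every $\beta\in S(x)$ there is a side $\alpha$ of a point of $B(x)$ such that $\beta\preceq\alpha$.
\end{Proposition}
\begin{proof}
Let $P$ be the set of $\beta\in S$ for which this fails, and suppose that $P\ne\emptyset$. The sides of points of $B(x)$ are not in $P$. Hence $P\ne S$, and $\bar\beta\notin S$ for all $\beta\in P$.

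Take a reduction $g$. By transitivity, there is a small $\varepsilon<\delta'$ such that no iterate of a side in $S\setminus P$ lies in $N_\varepsilon(\beta)$ for any $\beta\in P$. By \eqref{EqHom}, no neighbourhood of a side in $S$ is a homterval. So we can fix $n$ with $Z_n(\beta)\subset N_{\varepsilon/2}(\beta)$ for all $\beta\in P$.

Apply Lemma~\ref{LemExc} to $\cu=\bigcup_{\beta\in P}Z_n(\beta)$, to any $\alpha\in S\setminus P$, and to $m\to\infty$. We have $W=Z_n(\beta)$ for some $\beta\in P$, and we put $T=N_\varepsilon(\beta)$. In Proposition~\ref{PropPor}, condition (a) holds with $\kappa=1$, condition (b) is item (3) of the lemma, and (d) holds with $i=t$.

By the choice of $\varepsilon$, every cut is caused by a side in $P$. By item (1), there are at most $\#P$ cuts $j\le s$. A cut $j$ with $s<j\le t-n$ has $x_j\in\cu$, so by item (2) there are at most $n$ of these. Thus (c) holds with $N=\#P+2n$, and Proposition~\ref{PropPor} gives a contradiction.
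\end{proof}

\section{The number of attractors: proof of Theorem~\ref{ThA}}

\begin{Proposition}\label{PropDich}
For almost every $x\in X$, either $\omega(x)$ is a full cycle of intervals or $\omega(x)=\bigcup_{\alpha\in S(x)}V(\alpha)$.
\end{Proposition}
\begin{proof}
Let $x$ be typical. By Proposition~\ref{PropB} we may assume that $S\ne\emptyset$, and we fix $\alpha\in S$. Put $A=\omega(x)$ and $V=\bigcup_{\beta\in S}V(\beta)\subset A$. Suppose that there is a point $q\in A\setminus V$.

Assume first that $A$ is nowhere dense. Then so is the closure of the orbit of $x$. Choose rationals $a<q<b$ outside this closure, such that $[a,b]$ misses $V\cup\overline\Omega$ and contains no point of $\cc$ other than possibly $q$. Add $a$ and $b$ to $\cc$ and take a reduction. Apply Lemma~\ref{LemExc} with $n=1$, where $\cu$ is the union of the one or two laps in $T=(a,b)$. There are holes at both ends of $T$, so (a) of Proposition~\ref{PropPor} holds. There are no cuts, as $\overline T\cap V=\emptyset$. Also, $W$ and $T$ share the endpoint $a$ or $b$. Proposition~\ref{PropPor} gives a contradiction.

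So $A$ is a cycle of intervals. Take a reduction $g$ and an open interval $T$ with $\overline T\subset A\setminus V$. As $A$ contains no homterval, there is a cylinder $W$ with $\overline W\subset T$. Apply Lemma~\ref{LemExc} with $\cu=W$. Again $T$ has no cuts. By Proposition~\ref{PropKoebe}, $g^t$ maps $W_0$ onto $W$ with uniformly bounded distortion. Moreover $|W_0|\to0$ as $m\to\infty$. Otherwise $x$ would belong to a homterval, and so would the points of its orbit in the interior of $A$.

Let $E$ be the set of $y\in[0,1]$ whose orbit avoids the holes and has omega-limit set $A$. Only countably many such sets occur, so we may assume that $x$ is a density point of $E$. Since $g(E)\subset E$, bounded distortion shows that $E$ has full measure in $W$. By Lemma~\ref{LemCycle}, the images of $W$ cover $A$ up to a finite set. Hence $A$ is full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThA}]
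Item (1) is Proposition~\ref{PropB}. Item (2) follows from Propositions~\ref{PropDich} and~\ref{PropDom}.

For (3), fix a non-empty set $B\subset\cc$. Suppose that some $c\in B$ is an interior point of a full cycle $A$. Every orbit with $B(x)=B$ enters $A$. As preimages of null sets are null, $\omega(x)=A$ for almost all such $x$.

Suppose now that there is no such $c$, and let $B(x)=B$. Then $\omega(x)$ is not a full cycle, since by Lemma~\ref{LemCycle} it would have an interior point in $\cc$, and that point would belong to $B(x)$. So $\omega(x)$ is given by the formula in (2), which involves only $B$.

There are $2^d-1$ non-empty subsets of $\cc$. The last assertion follows from the description of $[0,1]\setminus X$ in Section~2.
\end{proof}

\section{Maps with many attractors: proof of Theorem~\ref{ThB}}

We build one wandering interval for each non-empty subset of $\cc$. The left sides of the exceptional points supply contraction. The right sides direct each wandering interval to the points of its own subset.

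\subsection{The maps}

Let $h_0(y)=y/4$, $h_1(y)=1-y/4$ and $I=[0.16,0.96]$. Composition is written as a product. The affine maps $a=h_0h_1^2$ and $b=h_1$ send $I$ into itself. The map $a$ is increasing, with $a(I)\subset[0.19,0.21]$. The map $b$ is decreasing, with $b(I)=[0.76,0.96]$. For $1\le i\le d$, the increasing maps $u_i=ab^{2i}a$ send $I$ onto pairwise disjoint subintervals of $a(I)$. Put
$$\iota=h_1h_0a,\qquad \iota_i=h_0^2u_i\quad(i<d),\qquad \iota_d=h_1h_0^2u_d.$$
Then $\iota$ and $\iota_d$ are decreasing and send $I$ into $(0.98,1)$. The other $\iota_i$ are increasing and send $I$ into $(0.01,0.02)$.

Fix $c_1<\dots<c_d$ in $(0.4,0.6)$, with indices read modulo $d$. Fix $\eta\in(0,0.01)$ such that the intervals $[c_j-\eta,c_j+\eta]$ are disjoint. Let
$$N=2^d-1,\qquad\theta=10^{2d+2},\qquad\ell=\theta^N-2.$$
Given $w_j,v_j\in I$, define $f(x)=4x$ on $[0,0.24]$, $f(x)=4(1-x)$ on $[0.76,1]$, and
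$$f(c_j-t)=\iota(w_j+t^2),\qquad f(c_j+t)=\iota_j(v_j+t^\ell)\qquad(0<t\le\eta).$$
On each lap these pieces are monotone in the same direction and correctly ordered. So they extend to a non-flat piecewise $C^\infty$ map with $\cc=\{c_1,\dots,c_d\}$. It remains to choose the $w_j$ and $v_j$.

Call a map $F$ a \emph{branch} if, for some $r\ge0$, we have $f^rF=\mathrm{id}$ and the maps $F,fF,\dots,f^{r-1}F$ take their values in
$$[0.04,0.24]\cup[0.76,1]\cup\bigcup_j\,[c_j-\eta,c_j).$$
This notion does not depend on the $v_j$. Compositions of branches are branches, and $a$, $b$, $\iota$ and $h_0u_i$ are branches on $I$.

Write $\cn(F)=\sup|D^2F/DF|$, so that $\cn(FG)\le\cn(F)\sup|DG|+\cn(G)$. Let $n_0$ be a large even integer, and put $n_k=10^kn_0$. The constants implied by $\asymp$ and $\lesssim$ depend neither on $n_0$ nor on the indices.

\subsection{The left critical values}

Given a sequence $(y_k)_{k\ge1}$ in $a(I)$, define increasing maps of $I$ into itself by $\Phi_k=b^{n_k}$ for $1\le k\le d$ and, for $k\ge1$,
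$$q_k(y)=c_{k+1}-\sqrt{\Phi_{k+1}b(y)-\Phi_{k+1}(y_{k+1})},\qquad \Phi_{k+d}=\Phi_k\,a\,q_k\,b^{n_{k+d}}.$$
This is a valid recursion because $d\ge2$. Put $\lambda_k=|\Phi_k(I)|$ and $\rho_k=\lambda_{k+1}^{1/2}$. We claim that
\begin{equation}\label{EqPhi}
\cn(\Phi_k)\le1,\qquad 4^{-1.1n_k}\le\lambda_k\le4^{-n_k}.
\end{equation}
This is clear for $k\le d$. If it holds for $k+1$, then the expression under the square root and the modulus of its derivative are $\asymp\lambda_{k+1}$, since $b(I)$ lies to the right of $a(I)$. Hence
\begin{equation}\label{Eqq}
c_{k+1}-q_k\asymp Dq_k\asymp\rho_k,\qquad\cn(q_k)\lesssim1,\qquad4^{-5.5n_k}\le\rho_k\le4^{-5n_k}.
\end{equation}
If \eqref{EqPhi} also holds for $k$, we get $\cn(\Phi_{k+d})\lesssim4^{-n_{k+d}}$ and $\lambda_{k+d}\asymp\lambda_k\rho_k4^{-n_{k+d}}$. As $6.6n_k\le0.066\,n_{k+d}$, this proves \eqref{EqPhi} for $k+d$.

Each $q_k$ depends continuously on finitely many terms of the sequence. By the Schauder--Tychonoff theorem on $a(I)^{\mathbb N}$, we can choose the sequence so that
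$$y_k=a\,q_k\,b^{n_{k+d}}(y_{k+d})\quad\text{for all }k.$$
Then $\Phi_k(y_k)=\Phi_{k+d}(y_{k+d})$, and we define $w_k=\Phi_k(y_k)$, which depends only on $k$ modulo $d$. With this choice $fq_k=\iota\,\Phi_{k+1}b$. By induction, all the $\Phi_k$ and $q_k$ are branches.

Let $Y_k$ be the closed interval with centre $c_{k+1}$ and radius $4^{-6n_k}$. The point $e_k=a^{-1}(y_k)$ belongs to $q_k(I)$, so $y-e_k\asymp\rho_k$ for $y\in Y_k$. Therefore
$$\zeta_k(y)=c_k-\sqrt{\Phi_ka(y)-w_k}$$
is defined on $Y_k$, the expression under the root being $\asymp\lambda_k\rho_k$. It is decreasing, and it is a branch because $f\zeta_k=\iota\,\Phi_ka$. Moreover,
\begin{equation}\label{Eqzeta}
|D\zeta_k|\asymp(\lambda_k/\rho_k)^{1/2},\qquad4^{n_k}\le|D\zeta_k|\le4^{3n_k},\qquad\cn(\zeta_k)\lesssim1/\rho_k.
\end{equation}
So the iterate of $f$ that inverts $\zeta_k$ contracts strongly.

\subsection{The right critical values}

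Let $B_1,\dots,B_N$ be the non-empty subsets of $\{1,\dots,d\}$. Choose a sequence $i(n)$, $n\ge1$, such that for each $r\le N$ the terms $i(r),i(r+N),i(r+2N),\dots$ run periodically through $B_r$. Let $n^+$ be the first index after $n$ with $i(n^+)=i(n)$. Put $X_n=\theta^nn_0$ and
$$J_n=c_{i(n)}+(4^{-2X_n},4^{-X_n}).$$

Given $n$, write $c=c_{i(n+N)}$. Among the indices $k$ with $c_{k+1}=c$, let $k$ be the largest with $6n_k\le X_{n+N}$, and let $k'$ be the smallest with $n_{k'}\ge X_{n+N}$. Then
\begin{equation}\label{Eqk}
n_k\ge\frac{X_{n+N}}{6\cdot10^d},\qquad n_{k'}\le10^dX_{n+N},\qquad q_{k'}(I)\subset(c-4^{-4X_{n+N}},c)\subset Y_k.
\end{equation}

We now define increasing branches $\Theta_n:I\to I$ satisfying
\begin{equation}\label{EqTheta}
\cn(\Theta_n)\lesssim1,\qquad|\Theta_n(I)|\ge4^{-6\cdot10^dX_{n+N-1}}.
\end{equation}
If the value $i(n)$ appears for the first time at $n$, let $\Theta_n$ be the identity. Suppose that $\Theta_n$ is defined. By \eqref{Eqzeta}, \eqref{Eqk}, \eqref{EqTheta} and the choice of $\theta$,
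$$|\Theta_n(I)|\,|D\zeta_k|\ge4^{(1/6-0.06)10^{-d}X_{n+N}}\ge4^{5X_n}.$$
So there is an odd integer $m_n\ge1$ such that the increasing branch $G_n=\Theta_nb^{m_n}\zeta_k$ satisfies
\begin{equation}\label{EqG}
DG_n\asymp4^{3X_n}\quad\text{on }Y_k.
\end{equation}
Put $\Theta_{n^+}=G_nq_{k'}$. By \eqref{Eqq} and \eqref{Eqzeta}, we have $|D(\zeta_kq_{k'})|\le1/2$ and $\cn(\zeta_kq_{k'})\lesssim1$. Thus $\cn(\Theta_{n^+})\le\cn(\Theta_n)/2+C$ with a fixed $C$. Also $|\Theta_{n^+}(I)|\asymp4^{3X_n}\rho_{k'}$, which is at least $4^{-6\cdot10^dX_{n+N}}$. So \eqref{EqTheta} holds for $n^+$.

The compact intervals $\Theta_n(I)$ with $i(n)=i$ are nested. We choose $v_i$ in their intersection. This completes the definition of $f$.

\begin{proof}[Proof of Theorem~\ref{ThB}]
Let $i=i(n)$ and $c_i+t\in J_n$. We have $v_i=G_n(p_n)$ for some $p_n\in q_{k'}(I)$. Recall that $X_{n+N}=(\ell+2)X_n$ and that $Y_k$ has radius at least $4^{-X_{n+N}}$. By \eqref{EqG}, we can write $v_i+t^\ell=G_n(y)$ with $y\in Y_k$ and
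$$y-p_n\asymp4^{-3X_n}t^\ell\in\big(4^{-2X_{n+N}+X_n},\ 4^{-X_{n+N}-X_n}\big).$$
As $0<c-p_n<4^{-4X_{n+N}}$, it follows that $y\in J_{n+N}$. Since $f(c_i+t)=\iota_iG_n(y)$, an iterate of $f$ maps $J_n$ homeomorphically into $J_{n+N}$. On the way, the orbit of $c_i+t$ visits $[0,0.04)$ exactly once, at $h_0^2u_i(v_i+t^\ell)$.

So $J_r$ is a homterval for each $r\le N$, and for $x\in J_r$ we have
\begin{equation}\label{EqIso}
\omega(x)\cap[0,0.03]=\{h_0^2u_i(v_i)\,;\,i\in B_r\}.
\end{equation}
The set $\omega(x)$ is infinite. Indeed, it contains the orbit of $v_i$ for $i\in B_r$, and this orbit passes through points $p_n\notin\cc$ that accumulate on $\cc$. Hence $J_r$ is a wandering interval, and $A_r=\omega(x)$ does not depend on $x\in J_r$.

The intervals $u_i(I)$ are disjoint. So \eqref{EqIso} shows that the attractors $A_1,\dots,A_N$ are distinct and have isolated points. By Theorem~\ref{ThA} there are no others.
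\end{proof}

\section{Wandering intervals for Lorenz maps: proof of Theorem~\ref{ThC}}\label{SecC}

We have $f_v(0_-)=1=f_v(1)$. So $f_v$ is not renormalizable, and its critical value $1$ is a periodic point. Hence it has no Cherry attractor, and we only have to find a wandering interval.

Call $v\in(-1,-1/2)$ \emph{periodic} if $f_v^{n-1}(v)=0$ for some $n\ge2$. Then $G=f_v^n$ is defined on a small interval $(0,\rho]$, where it satisfies $G(x)\asymp x^2$, $DG(x)\asymp x$ and $DG\le1/4$. On this interval $2^{-m}\log G^m(x)$ converges to a negative limit, equal to $\log x+O(1)$.

A compact interval $J$ is \emph{captured} if its iterates avoid $0$ and one of them, $[a_0,b_0]$, lies in $(0,\rho)$. We then put $[a_m,b_m]=G^m([a_0,b_0])$ and define the \emph{width}
$$w_v(J)=\lim_{m\to\infty}\frac{\log a_m}{\log b_m}\ge1.$$

\begin{Lemma}\label{LemStep}
Let $v$ be periodic, and let $J$ be captured with $w_v(J)<1.1$. There are periodic parameters $v'\to v$ for which $J$ is captured and $w_{v'}(J)\to w_v(J)$, and for which the orbit of $v'$ contains a point tending to $1$.
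\end{Lemma}
\begin{proof}
Implied constants may depend on $v$ and $J$. For $v'$ slightly smaller than $v$, put $-\varepsilon=f_{v'}^{n-1}(v')$. Both branches are increasing and $\partial_vf_v\ge0$, so $d\varepsilon/dv'<0$. We use $\varepsilon$ as the parameter, and write $f=f_{v'}$ and $G_\varepsilon=f^n$. On $(0,\rho]$ we have
$$G_\varepsilon(x)+\varepsilon\asymp x^2,\qquad DG_\varepsilon(x)\asymp x,\qquad DG_\varepsilon\le1/2,\qquad G_\varepsilon-G=O(\varepsilon).$$
Take $m$ large and put $\varepsilon_0=b_m^{3/2}$. We look for $\varepsilon$ in $[\varepsilon_0,C\varepsilon_0]$, where $C$ is a large constant. The symbol $o(1)$ refers to $m\to\infty$.

\smallskip\noindent\emph{Closing the critical orbit.}
Define $z_0=0$ and $G_\varepsilon(z_{i+1})=z_i$. Then $z_{i+1}^2\asymp z_i+\varepsilon$, and so $z_i\asymp\varepsilon^{2^{-i}}$ for $i\ge1$, for as long as these points exist in $(0,\rho]$. Fix a large constant $L$, and choose $j$ with $L\le2^{-j}|\log\varepsilon_0|<2L$. Then $z_1,\dots,z_j$ exist and depend continuously on $\varepsilon$. They are smaller than $\min\{\rho/2,1/4\}$, and $z_j\asymp1$. Note that $j=O(\log|\log\varepsilon|)$.

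Let $\psi$ be the inverse of the right branch of $f$, restricted to $[0,1]$. Its iterates converge exponentially to the fixed point $1$, whose multiplier is $\mu=1/(2-2v')$. Hence
$$D\psi^p\asymp\mu^p\asymp1-\psi^p\quad\text{on }[0,1/2].$$
For $p=O(|\log\varepsilon_0|)$, the number $\mu^p$ varies only by a factor $1+o(1)$ over our range of parameters. Choose $p$ with $\mu^p\asymp C\varepsilon_0^2$. If $C$ is large, then $2\varepsilon^2-(1-\psi^p(z_j))$ changes sign on $[\varepsilon_0,C\varepsilon_0]$. Fix $\varepsilon$ at a zero. Then
$$f(-\varepsilon)=1-2\varepsilon^2=\psi^p(z_j).$$
So $v'$ is periodic, its orbit contains $1-2\varepsilon^2$, and its return map is $\widehat G=G_\varepsilon^j\,f^{p+1}\,G_\varepsilon$.

\smallskip\noindent\emph{The new return map.}
Let $0<x\le\varepsilon^{0.55}$. Then $G_\varepsilon(x)+\varepsilon\asymp x^2\le\varepsilon^{1.1}$. Near $-\varepsilon$ the derivative of $f$ is $\asymp\varepsilon$, while $D\psi^p\asymp\varepsilon^2$. So the point $y=f^{p+1}G_\varepsilon(x)$ satisfies
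$$y-z_j\asymp x^2/\varepsilon\le\varepsilon^{0.1}.$$
For $2\le i\le j$ and $0\le u\le1$, we have $z_{i-1}\le G_\varepsilon((1+u)z_i)\le(1+C'u)z_{i-1}$ with a fixed $C'$. As $(C')^j\varepsilon^{0.1}\to0$, it follows that $G_\varepsilon^i([z_j,y])\subset[z_{j-i},2z_{j-i}]$ for all $i<j$. Therefore, on $[z_j,y]$,
$$DG_\varepsilon^j=e^{O(j)}z_1z_2\cdots z_j=\varepsilon^{1+o(1)}.$$
This contraction cancels the expansion $1/\varepsilon$. We obtain
$$\widehat G(x)=\varepsilon^{o(1)}x^2\quad\text{uniformly on }(0,\varepsilon^{0.55}].$$
Thus $\widehat G$ maps this interval into itself, and on it
\begin{equation}\label{EqLog}
\lim_{k\to\infty}2^{-k}\log\widehat G^k(x)=\log x+o(|\log\varepsilon|).
\end{equation}

\smallskip\noindent\emph{The interval $J$.}
Write $w=w_v(J)$. We have $b_m=\varepsilon^{2/3+o(1)}$ and $a_m=\varepsilon^{2w/3+o(1)}\gg\varepsilon$. The perturbation moves $a_0$ and $b_0$ by $O(\varepsilon)$. Since $DG_\varepsilon\le1/2$ and $G_\varepsilon-G=O(\varepsilon)$, it moves all the $a_i$ and $b_i$ with $i\le m$ by $O(\varepsilon)$. So the iterates of $J$ avoid $0$ until they reach $[(1+o(1))a_m,(1+o(1))b_m]$, which lies in $(0,\varepsilon^{0.55}]$. Hence $J$ is captured, and \eqref{EqLog} gives $w_{v'}(J)=w+o(1)$.
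\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThC}]
The parameter $v_0=-1/\sqrt2$ is periodic. For small $a>0$, the interval $J=[a,2a]$ is captured and has width less than $1.1$.

Apply Lemma~\ref{LemStep} repeatedly. We obtain periodic parameters $v_k$, $k\ge1$, for which $J$ is captured with width less than $1.1$ and the orbit of $v_k$ meets $(1-1/k,1)$. For each $k$ there is a time $t_k$ with the following two properties. The intervals $f_{v_k}^i(J)$ with $i\le t_k$ avoid $0$. Among those with $k\le i\le t_k$, one lies in $(0,1/k)$ and one lies in $(1-1/k,1)$. These properties persist on a closed neighbourhood $\Pi_k$ of $v_k$. By choosing each $v_{k+1}$ close enough to $v_k$, we make the $\Pi_k$ nested.

For $v\in\bigcap_k\Pi_k$, the interval $J$ is a homterval, and the omega-limit set of each of its points contains $0$ and $1$. No periodic-like orbit contains both of these points, since $1$ is fixed. So the itinerary of $J$ is not eventually periodic, and $J$ is a wandering interval.
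\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A. Blokh, M. Lyubich, \emph{Measurable dynamics of $S$-unimodal maps of the interval}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 545--573.

\bibitem{BPP14} P. Brand\~ao, J. Palis, V. Pinheiro, \emph{On the finiteness of attractors for one-dimensional maps with discontinuities}, arXiv:1401.0232.

\bibitem{BPP} P. Brand\~ao, J. Palis, V. Pinheiro, \emph{On the finiteness of attractors for piecewise $C^2$ maps of the interval}, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1506.00276.

\bibitem{CV} E. Colli, E. Vargas, \emph{Non-trivial wandering domains and homoclinic bifurcations}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{KSP} G. Keller, M. St.~Pierre, \emph{Topological and measurable dynamics of Lorenz maps}, in: Ergodic Theory, Analysis, and Efficient Simulation of Dynamical Systems, Springer, 2001.

\bibitem{Ly} M. Lyubich, \emph{Ergodic theory for smooth one-dimensional dynamical systems}, Stony Brook IMS preprint, 1991.

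\bibitem{MM} M. Martens, W. de Melo, \emph{Universal models for Lorenz maps}, Ergodic Theory Dynam. Systems 21 (2001); arXiv:math/9610222.

\bibitem{MW} M. Martens, B. Winckler, \emph{On the hyperbolicity of Lorenz renormalization}, Comm. Math. Phys. 325 (2014); arXiv:1205.0829.

\bibitem{MvS} W. de Melo, S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.

\bibitem{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

\bibitem{Pi} V. Pinheiro, \emph{Topological and statistical attractors for interval maps}, arXiv:2109.04579.

\bibitem{vSV} S. van Strien, E. Vargas, \emph{Real bounds, ergodicity and negative Schwarzian for multimodal maps}, J. Amer. Math. Soc. 17 (2004), 749--782. Erratum: J. Amer. Math. Soc. 20 (2007), 267--268.

\end{thebibliography}

\end{document}
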